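\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\R}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\backslash}
\newcommand{\SL}{\op{SL}}
\newcommand{\SO}{\op{SO}}
\newcommand{\Hom}{\op{Hom}_H}
\newcommand{\st}{\op{st}}
\newcommand{\supp}{\op{supp}}
\newcommand{\C}{\mathcal C}
\newcommand{\Y}{\mathcal Y}
\newcommand{\h}{\mathfrak h}
\newcommand{\tm}{\tilde m}
\newcommand{\bW}{\mathbf W}
\newcommand{\bP}{\mathbf P}

\begin{document}

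\title[Measure rigidity for arbitrary discrete subgroups]{Measure rigidity and orbit closures of $\SL_2(\R)$ for arbitrary discrete subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Ratner-type measure rigidity theorem which holds for every discrete subgroup $\Ga$ of every connected real algebraic group $G$. Let $H<G$ be locally isomorphic to $\SL_2(\R)$, with diagonal subgroup $A$ and unipotent subgroup $U$. We show that an $A$-ergodic probability measure on $\Ga\ba G$ with positive entropy along $U$ is homogeneous transversally to $H$ and its centralizer: it induces an absolutely continuous measure on an orbit of an intermediate subgroup $H<L<G$. For any $H$-orbit whose bounded geodesic rays form a set of positive dimension, we deduce:
\begin{enumerate}
\item modulo the centralizer, its closure contains a subset of positive volume of such an $L$-orbit;
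\item if $H$ is irreducible in $G=\SL_n(\R)$, then $\Ga$ contains either a Zariski dense subgroup of a conjugate of $H$ or a lattice of a simple subgroup of higher rank.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be the identity component of a real linear algebraic group and let $\Ga<G$ be a discrete subgroup. Let $H<G$ be the image of a non-trivial homomorphism $\SL_2(\R)\to G$, acting on $\Ga\ba G$ from the right.

When $\Ga$ is a lattice, this action is described by Ratner's theorems: its ergodic invariant probability measures and its orbit closures are homogeneous (\cite{Ra1}, \cite{Ra2}). In infinite volume, analogous results are known for particular families of real hyperbolic manifolds. Orbit closures were classified by McMullen, Mohammadi and Oh in the convex cores of acylindrical $3$-manifolds (\cite{MMO1}, \cite{MMO2}), and by Lee and Oh for manifolds with Fuchsian ends of any dimension \cite{LO}. For the latter family, Miller recently classified the invariant Radon measures \cite{Mi}; see also \cite{Oh}. These works draw the recurrence they need from the geometry of the convex core. Some hypothesis is necessary, since quasi-Fuchsian manifolds can contain geodesic planes with fractal closures \cite{MMO1}.

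One would like to know how much of Ratner's theory is a consequence of recurrence alone. In this paper we prove a rigidity theorem whose only hypothesis is recurrence. Nothing is assumed about $\Ga$, about the rank of $G$, or about the position of $H$ in $G$.

\subsection*{Recurrent measures}
Let $a_t$ and $u_s$ be the images of $\op{diag}(e^{t/2},e^{-t/2})$ and $\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, and set $A=\{a_t\}$, $U=\{u_s\}$. In infinite volume there is often no $H$-invariant probability measure, so we start from $A$-invariant ones.

\begin{definition}
An $A$-invariant ergodic probability measure $m$ on $\Ga\ba G$ is \emph{$U$-recurrent} if its leafwise measures along $U$ are non-trivial. Equivalently, the entropy contribution $h_U(m)\in[0,1]$ of $U$ is positive.
\end{definition}

Let $Z$ be the centralizer of $H$ in $G$, and set
$$H'=HZ,\qquad \C=G/H',\qquad p:G\to\C .$$
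For $H=\SO^\circ(2,1)<\SO^\circ(d,1)$, the space $\C$ consists of the oriented circles in $\mathbb S^{d-1}$. Let $\tm$ be the $\Ga$-invariant lift of $m$ to $G$, and choose a probability measure $\mu$ equivalent to $\tm$. We call $\nu=p_*\mu$ the \emph{transverse measure} of $m$. Its measure class depends only on $m$.

\subsection*{Recurrent measures are transversally homogeneous}
Denote by $\mathcal L_H$ the collection of connected Lie subgroups $H<L<G$ which are generated by the $L$-conjugates of $H$. Their Lie algebras are perfect, so they are closed and algebraic.

\begin{theorem}\label{main}
Let $\Ga<G$ be any discrete subgroup, and let $m$ be a $U$-recurrent measure on $\Ga\ba G$. Then there exist $L\in\mathcal L_H$ and $g\in G$ such that:
\begin{enumerate}
\item {\rm (Carrier)} $m([g]LZ)=1$;
\item {\rm (Absolute continuity)} $\nu$ is absolutely continuous with respect to the smooth measure class on $\bigcup_{\ga\in\Ga}p(\ga gL)$;
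\item {\rm (Stabilizer)} the Zariski closure of $g^{-1}\Ga g\cap LZ\cap\op N_G(L)$ contains $L$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item No regularity can be expected along $H$ or $Z$. For $G=H$, every ergodic measure of positive entropy is $U$-recurrent, and taking products accounts for $Z$.
\item If $m$ is $H$-invariant, the theorem follows from \cite{Ra1}. The Bowen--Margulis--Sullivan and Burger--Roblin measures of hyperbolic manifolds were studied along $U$ in \cite{MO} and \cite{MS}, using their rotation invariance and Marstrand's projection theorem. A general $m$ has no such symmetry. To our knowledge the theorem is new also for lattices.
\item In contrast with \cite{EK} and \cite{Li}, the acting group $A$ is one-dimensional and does not commute with the recurrent direction. In contrast with \cite{BQ} and \cite{BEFR}, there is no random walk with independent increments.
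\end{enumerate}
\end{remark}

\subsection*{Orbit closures}
For $x\in\Ga\ba G$, the bounded geodesic rays of $xH$ are recorded by
$$\mathsf T(x)=\{s\in\R:\ \{xu_sa_{-t}:t\ge0\}\text{ is bounded}\}.$$

\begin{theorem}\label{orbit}
Suppose that $\mathsf T(x)$ has positive Hausdorff dimension. Then $\overline{xH}$ supports a $U$-recurrent measure. Consequently there are $L\in\mathcal L_H$ and $g\in G$, satisfying Theorem \ref{main}(3), such that
$$\{\ell\in L:[g]\ell\in\overline{xH'}\}$$
has positive Haar measure in $L$.
\end{theorem}

In $\SO^\circ(d,1)$, the members of $\mathcal L_H$ are conjugates of $\SO^\circ(k,1)$ \cite[\S3]{LO}. Hence we obtain:

\begin{corollary}
Let $\Ga<\SO^\circ(d,1)$ be convex cocompact with limit set $\Lambda$, and let $C$ be a circle with $\dim(C\cap\Lambda)>0$. Then there is a sphere $S$ of dimension at least one such that $\op{Stab}_\Ga(S)$ induces a Zariski dense group of M\"obius transformations of $S$, and $\overline{\Ga C}$ contains a set of positive measure of the circles in $S$.
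\end{corollary}

For manifolds with Fuchsian ends, the thickness established in \cite[\S4]{LO} gives the dimension hypothesis for every plane meeting the convex core. We stress that Theorem \ref{orbit} bounds an orbit closure from below. It does not classify all orbit closures, as \cite{LO} does for that family.

\subsection*{A lattice criterion in higher rank}
Suppose that $G$ is semisimple. Choose a closed positive Weyl chamber containing $v_H=\log a_1$. Let $2\rho$ be the sum of the positive roots with multiplicities, let $\Theta$ be the half sum of a maximal strongly orthogonal system of roots, and let $\psi_\Ga$ be the growth indicator of $\Ga$ (see \cite{LO2}).

\begin{theorem}\label{growth}
Let $G$ be semisimple, and suppose that $L=G$ in Theorem \ref{main}. Then
$$\psi_\Ga(v_H)\ge 2\rho(v_H)-1+h_U(m).$$
If moreover $G$ is simple of real rank at least two and $\Theta(v_H)\ge1$, then $\Ga$ is a lattice.
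\end{theorem}

In $\SL_n(\R)$, the number $\Theta(v_H)$ is the sum of the positive eigenvalues of $v_H$. So the condition $\Theta(v_H)\ge 1$ excludes only the conjugates of the block $\SL_2(\R)$. A single recurrent orbit therefore has a strong algebraic consequence:

\begin{corollary}\label{sln}
Let $H<\SL_n(\R)$ act irreducibly on $\R^n$, and let $\Ga<\SL_n(\R)$ be discrete. Suppose that $\dim\mathsf T(x)>0$ for some $x$. Then, after conjugating $\Ga$, one of the following holds:
\begin{enumerate}
\item $\Ga\cap H$ is Zariski dense in $H$;
\item $\Ga\cap L$ is a lattice in a simple subgroup $L>H$ of real rank at least two.
\end{enumerate}
For $n=3$, the second alternative says that $\Ga$ is a lattice in $\SL_3(\R)$.
\end{corollary}

\section{Outline of the proof}
The usual method compares two nearby $U$-orbits at the time when they diverge, and needs both to be in a good set at that time. A $U$-recurrent measure gives no control of this kind. We instead magnify $\nu$ at a typical point, and use only bounded elements of $H$.

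\subsection*{A second commuting flow}
The law of a tangent measure $\tau$ of $\nu$ is invariant under $A$ and under dilations. Together these form an action of $\R^2$. As in the product lemmas of Einsiedler--Katok \cite{EK} and Lindenstrauss \cite{Li}, this forces $\tau$ to be a product over the weight spaces of $A$. The same phenomenon is known for tangent sets of self-affine carpets \cite{BK}. Laws of tangent measures go back to \cite{Fu}, \cite{MP} and \cite{Ho}.

By recurrence, $\tau$ is also a product for a $U$-conjugate of $A$, which gives it translation symmetries. An entropy computation in the spirit of Margulis and Tomanov \cite{MT} then yields recurrence in a second direction of $H$. It follows that $\tau$ is Lebesgue measure on an $H$-invariant subspace $V$. It also follows that \emph{every algebraic object naturally attached to $\nu$ at a typical point is $H$-invariant} (Proposition \ref{fixed}).

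\subsection*{Intermediate subgroups}
As in \cite{LO}, the main difficulty comes from intermediate subgroups. The subspace $V$ is only first order information. It may depend on the scale, it need not be integrable, and $\nu$ may fluctuate around it at a smaller order. We magnify this fluctuation, whatever its size, and show that it is described by a function on $V$. The $\R^2$-action forces this function to be a polynomial, and $H$-invariance at nearby base points rules out a polynomial. So there is no fluctuation, and $V$ is tangent to a homogeneous submanifold carrying $\nu$. Since the size of the fluctuation is not known in advance, we work in an ultraproduct.

Both here and in the proof of absolute continuity, an unwanted behavior is excluded by producing an equivariant measure on a projective space. This idea is familiar from relative property (T) \cite{Bu}, and is used by Miller \cite{Mi} for invariant currents.

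\subsection*{Organization of the paper}
\begin{itemize}
\item Sections \ref{s:pre} and \ref{s:blow} set up notation and the blowups of $\nu$.
\item Sections \ref{s:prod} and \ref{s:two} determine the tangent measures.
\item Section \ref{s:car} constructs $L$.
\item Section \ref{s:sheet} shows that tangent measures fill the $L$-orbit.
\item Section \ref{s:ac} completes the proof of Theorem \ref{main}.
\item Section \ref{s:app} contains the applications.
\end{itemize}

\section{Weights, recurrence and fields}\label{s:pre}
Until the end of section \ref{s:ac}, $m$ is a fixed $U$-recurrent measure.

\subsection*{The transverse representation}
Let $W$ be the orthogonal complement of $\h$ in $[\h,\mathfrak g]$ for the Killing form of $\mathfrak g$, which is non-degenerate on $\h$. Then $\mathfrak g=\op{Lie}(H')\oplus W$, the space $W$ is $\op{Ad}(H')$-invariant, and $W$ has no non-zero $H$-fixed vector. We write $hw$ for $\op{Ad}(h)w$. For $g\in G$, the map $w\mapsto p(g\exp w)$ is an analytic chart of $\C$ at $p(g)$.

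Let $V$ be a non-zero subquotient of the $H$-module $W$. For $j\in\frac12\mathbb Z$, let $V_j$ be the subspace where $a_t$ acts by $e^{jt}$. Let $\mathsf e$ be the generator of $U$. We will use the following facts.
\begin{itemize}
\item $V$ has at least two weights, and $\h V=V$.
\item The $U$-fixed vectors generate $V$ and involve only positive weights.
\item For $j>0$, the map $\mathsf e:V_{j-1}\to V_j$ is onto, and $\mathsf e^{2j}:V_{-j}\to V_j$ is bijective.
\end{itemize}

\subsection*{Leafwise measures}
For $I\subset\R$, set $U_I=\{u_s:s\in I\}$. We refer to \cite[\S\S6--7]{EL} for the leafwise measures $m_x^U$. The ergodic components of an $A$-invariant probability measure have the same leafwise measures as the measure itself. For ergodic $m$,
$$h_U(m)=\lim_{\e\to0}\frac{\log m_x^U(U_{[-\e,\e]})}{\log\e}\quad\text{almost everywhere},$$
and this number vanishes if and only if $m^U_x$ is a Dirac mass. In that case there is a conull set meeting every $U$-orbit in at most one point. We use $U$-recurrence in the following form:
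\begin{equation}\label{rec}
\text{if $G_0\subset G$ is $\tm$-conull, then for a.e.\ $g$ we have $gu\in G_0$ for some $u\in U-\{e\}$.}
\end{equation}

The measure $\nu$ is $\Ga$-quasi-invariant and ergodic. Write $\tm=\int m_c\,d\nu(c)$. For almost every $c$, the measure $m_c$ is an $A$-invariant Radon measure on $p^{-1}(c)$, and $\ga_*m_c$ is proportional to $m_{\ga c}$.

\begin{lemma}\label{cover}
Let $\sigma$ be a Radon measure on a Lie group. Let $E,E',E_0$ be bounded neighborhoods of $e$ such that $E_0^{-1}E_0\subset E'$ and $E^{-1}$ is covered by $n$ left translates of $E_0$. Then for every Borel set $K$,
$$\int\frac{\sigma(yE\cap K)}{\sigma(yE')}\,d\sigma(y)\le n\,\sigma(K).$$
Similarly, for such subsets of $G$, we have $\int_{\Ga\ba G}\tm(gE)/\tm(gE')\,dm\le n$.
\end{lemma}
\begin{proof}
If $y$ lies in a left translate of $E_0$, then $yE'$ contains that translate. Hence $\int_{zE^{-1}}\sigma(yE')^{-1}d\sigma(y)\le n$ for every $z$. Apply Fubini's theorem.
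\end{proof}

\begin{definition}
Let $Y$ be a standard Borel $H'$-space. A \emph{field} on $Y$ is a Borel map $g\mapsto Q_g\in\op{Prob}(Y)$, defined over a $\Ga$-invariant $\nu$-conull subset of $\C$, such that
$$Q_{\ga gh}=h^{-1}Q_g\qquad(\ga\in\Ga,\ h\in H').$$
Its \emph{average} $\overline Q=\int_{\Ga\ba G}Q_g\,dm$ is an $A$-invariant probability measure on $Y$.
\end{definition}

\section{Blowups of the transverse measure}\label{s:blow}
Fix a non-principal ultrafilter on $\mathbb N$ and a Riemannian metric on $\C$. We use Loeb measures and their Fubini theorem (\cite{Lo}, \cite{Ke}). Ultrapowers are marked by a star and $\st$ is the standard part. For hyperreals, $a=O(b)$ means that $a/b$ is finite, $a=o(b)$ that it is infinitesimal, and $a\asymp b$ that $a=O(b)$ and $b=O(a)$.

Let $(\Omega,\bP)$ be the Loeb ultraproduct of the probability spaces
$$\Big(\C\times[e^{-2n},e^{-n}],\ \nu\times\frac{dr}{nr}\Big).$$
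For almost every $(c,r)\in\Omega$, the point $c^\circ=\st(c)$ exists, and it has law $\nu$. For real $t>0$, the map $(c,r)\mapsto(c,tr)$ preserves $\bP$. The action of $\Ga$ on $\Omega$ is non-singular, and by Lusin's theorem its Radon--Nikodym derivative is that of $\nu$ at $c^\circ$. By Lemma \ref{cover}, applied in charts, almost surely
\begin{equation}\label{doub}
\nu(B(c,tr))\asymp\nu(B(c,r))\quad\text{for all real }t>0.
\end{equation}

Given $g\in p^{-1}(c^\circ)$, let $g^*$ be the point over $c$ of the form $g\exp w$ with $w\in{}^*W$ infinitesimal. Set
$$\bW=\{w\in{}^*W:|w|=O(r)\},\qquad \pi:\bW\to W,\quad\pi(w)=\st(w/r).$$
Pull back $\nu/\nu(B(c,r))$ by the chart $w\mapsto c_w:=p(g^*\exp w)$, and let $\la$ be the associated Loeb measure on $\bW$. By \eqref{doub}, the \emph{tangent measure}
$$\tau=\pi_*\la$$
is a Radon measure on $W$ whose support contains $0$. We consider $\la$ and $\tau$ up to positive scalars, and call $c$ the \emph{root}.

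Replacing $g$ by $gh$ replaces $\la$ by $h^{-1}\la$. Replacing $(c,g)$ by $(\ga c,\ga g)$ almost surely leaves $\la$ unchanged. This follows from the Lebesgue differentiation theorem for the Radon--Nikodym derivative of $\ga$, together with Egorov's theorem.

An \emph{observable} is a measurable function $\Phi(c,r;g)$, with values in a standard Borel $H'$-space, such that $\Phi(\ga c,r;\ga gh)=h^{-1}\Phi(c,r;g)$. Its conditional law given $c^\circ$ is a field. In particular $\tau$ has a field $Q$, and each $Q_g$ is invariant under dilations. If $\tau_{g,r}$ is the pullback of $\nu$ by $w\mapsto p(g\exp rw)$, then Lusin's theorem gives
\begin{equation}\label{young}
\int b(g)\,Q_g(F)\,d\mu=\lim\frac1n\int_{e^{-2n}}^{e^{-n}}\!\int b(g)F(\tau_{g,r})\,d\mu\,\frac{dr}r
\end{equation}
along the ultrafilter, for bounded Borel $b$ and bounded continuous $F$.

\subsection*{Moving the root}
Define the analytic germ $\chi:W\times W\to W$ by
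$$\exp(w)\exp(\chi(w,w'))H'=\exp(w')H'.$$
It is $H'$-equivariant, its linear part is $w'-w$, and
\begin{equation}\label{ray}
\chi(tw,t'w)=(t'-t)w.
\end{equation}
Moving the root from $c$ to $c_w$ changes the chart by $\chi(w,\cdot)$, followed by an infinitesimal element of ${}^*H'$. So it replaces $\tau$ by the translate $\tau-\pi(w)$. We call an observable \emph{covariant} if, like $\tau$, it is translated by $-\pi(w)$ when the root is moved and dilated when $r$ is rescaled.

\begin{lemma}\label{root}
\begin{enumerate}
\item If $\Omega_0\subset\Omega$ is conull, then almost surely $(c_w,r)\in\Omega_0$ for $\la$-almost all $w$.
\item Let $\tau$ have law $\overline Q$, and draw $v$ from a probability measure equivalent to $\tau$. Then the law of $\tau-v$ is equivalent to $\overline Q$.
\item Suppose that $\tau$ is almost surely Lebesgue measure on a subspace $V$. Then the law of a covariant observable, given $(c^\circ,V)$, is invariant under dilations and under translations by $V$.
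\end{enumerate}
\end{lemma}
\begin{proof}
Fix $R\in\mathbb N$, and draw $c'$ from the normalized restriction of $\nu$ to $B(c,Rr)$. By \eqref{doub}, the exchange of $c$ and $c'$ is non-singular for the Loeb law of $(c,c',r)$, with derivative $\st\big(\nu(B(c,Rr))/\nu(B(c',Rr))\big)$. So the law of $(c',r)$ is equivalent to $\bP$. Since $\st(c')=c^\circ$, this gives (1) and (2).

In (3) the derivative is $1$. Hence the conditional law is unchanged by a uniformly random translation in a ball of radius $R$ in $V$. Let $R\to\infty$.
\end{proof}

\section{Product structure and additional invariance}\label{s:prod}

\begin{proposition}\label{prod}
$\overline Q$-almost every $\tau$ is a product $\bigotimes_j\tau_j$ of measures on the weight spaces $W_j$.
\end{proposition}
\begin{proof}
Let $j$ be the highest weight, and write $W=W_j\oplus W'$. The map $T=e^{-j}a_1$ preserves $\overline Q$, is the identity on $W_j$, and contracts $W'$. Take $\alpha,\alpha'\in C_c(W_j)$ and $\beta,\beta'\in C_c(W')$, supported in open balls $B$ and $B'$ centered at $0$. Set
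$$D(\tau)=\frac{\tau(\alpha\otimes\beta)\tau(\alpha'\otimes\beta')-\tau(\alpha\otimes\beta')\tau(\alpha'\otimes\beta)}{\tau(B\times B')^2}.$$

We claim that for any Radon measure $\tau$, the functions $v\mapsto D(T^{-n}(\tau-v))$ tend to $0$ locally in $\tau$-measure. We may assume that $\tau$ has compact support. Disintegrate $\tau=\int\tau_y\,d\sigma(y)$ over $W'$, and choose a compact set $K$ with $\sigma(K^c)<\e$ on which $y\mapsto\tau_y$ is continuous. By Lemma \ref{cover}, the proportion of $K^c$ in $y+T^nB'$ has $\sigma$-integral at most a constant times $\e$, uniformly in $n$. Let $v=(x,y)$ with $y\in K$ and $x\in\supp\tau_y$. The conditional measures over $K\cap(y+T^nB')$ converge uniformly to $\tau_y$, and $\tau_y(x+B)>0$. So $D(T^{-n}(\tau-v))$ is small when $n$ is large and the above proportion is small. This proves the claim.

By Lemma \ref{root}(2), $D(T^{-n}\tau)\to0$ in $\overline Q$-probability. As $\overline Q$ is $T$-invariant, $D=0$ almost surely. Thus $\tau=\tau_j\otimes\tau'$. The law of $\tau'$ is again invariant under $A$ and dilations, and satisfies Lemma \ref{root}(2). We conclude by induction on the number of weights.
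\end{proof}

Let $V=V(\tau)$ be the span of $\supp\tau$. Let $S=S(\tau)\subset V$ be the closed group of translations which preserve $\tau$ up to a scalar. Consider the distance from $0$ to the non-identity components of $S$, and the norm of the logarithm of the scalar character on the identity component. Both have dilation invariant laws, so they are $\infty$ and $0$ respectively. Hence almost surely $S$ is a subspace and $\tau$ is $S$-invariant. By Proposition \ref{prod}, $S$ and $V$ are $A$-invariant.

\begin{lemma}\label{shear}
$\overline Q$-almost surely, $\mathsf eV\subset S$.
\end{lemma}
\begin{proof}
By \eqref{rec}, for almost every $g$ there is $u\ne e$ such that $\tau$ and $\tau'=u^{-1}\tau$ are both products for $Q_g$-almost all $\tau$. The subspace $W_{\ge j}$ is $U$-invariant. Computing the conditional measures of $\tau=u\tau'$ on its cosets in two ways, we get
$$\tau_{\ge j}\ \propto\ u\tau'_{\ge j}+(uy)_{\ge j}$$
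for $\tau'_{<j}$-almost every $y$. This is a closed condition on $y$, so it holds on $\supp\tau'_{<j}$, which contains $0$. Therefore $(uy)_{\ge j}\in S$ on this support. For $y\in\supp\tau'_{j-1}$, this says that $uy-y\in S$. Such vectors $y$ span $u^{-1}V$, so $(1-u^{-1})V\subset S\subset V$. Taking the logarithm of $u^{-1}$ gives the claim.
\end{proof}

Let $\mathsf B$ be the product of the open unit balls $\mathsf B_j\subset W_j$.

\begin{corollary}\label{vol}
For $t>0$, we have $\displaystyle\int\log\frac{\tau(a_t\mathsf B)}{\tau(\mathsf B)}\,d\overline Q\ge0$.
\end{corollary}
\begin{proof}
By dilation invariance, $\int\log(\tau_j(e^t\mathsf B_j)/\tau_j(\mathsf B_j))\,d\overline Q=td_j$ for some $d_j\ge0$. By the ergodic theorem, $d_j$ is the mean local dimension of $\tau_j$ at $0$. This local dimension is at least $\dim S_j$. It is at most $\dim V_j$ by Lemma \ref{root}(2), since that bound holds at $\tau_j$-almost every point. For $j>0$, Lemma \ref{shear} shows that $\mathsf e^{2j}$ embeds $V_{-j}$ in $S_j$. Hence $d_j\ge d_{-j}$, and the integral equals $t\sum_j jd_j\ge0$.
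\end{proof}

\section{Recurrence in a second direction}\label{s:two}

\begin{proposition}\label{two}
For $\tm$-almost every $g$, the measure $m_{p(g)}$ is not carried by $gAUZ$.
\end{proposition}
\begin{proof}
Suppose not. By ergodicity, $m_c$ is carried by $gAUZ$ for almost every $g$, where $c=p(g)$. Let $B_0$ be a small open ball about $e$ in $AZ$, with radius chosen so that $m_c(g\,\partial B_0\,U)=0$ for almost all $g$. Let $U^+$ be the unipotent subgroup of $H$ opposite to $U$. Set
$$B=U^+_{(-1,1)}B_0U_{(-1,1)},\qquad E_{r,t}=a_t\exp(r\mathsf B)Ba_{-t}=\exp(ra_t\mathsf B)\,a_tBa_{-t}.$$
Fix $t>0$ and consider the function on $\Ga\ba G$ given by
$$D_r(g)=\log\frac{\tm(gE_{r,t})}{\tm(gE_{r,0})}=\log\frac{\tm(ga_tE_{r,0})}{\tm(gE_{r,0})}.$$

Let $E_0=\exp(\delta r\mathsf B)B'$, where $\delta>0$ and the neighborhood $B'\subset H'$ are small but independent of $r$. Then $E_0^{-1}E_0\subset E_{r,0}\cap E_{r,t}$ for small $r$. Bounded products of all these sets have Haar measure comparable to $r^{\dim W}$, so Lemma \ref{cover} applies with $n$ independent of $r$. Hence $\int e^{|D_r|}dm$ is bounded. Thus the $D_r$ are uniformly integrable coboundaries, and $\int D_r\,dm=0$.

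Apply the differentiation theorem to the functions $c\mapsto m_c(\varphi)$, $\varphi\in C_c(G)$. With Lemma \ref{cover}, it gives
$$D_r(g)\ge\log\frac{\tau_{g,r}(a_t\mathsf B)}{\tau_{g,r}(\mathsf B)}+\Delta_t(g)-\e_r(g),\qquad
\Delta_t(g):=\log\frac{m_c(gB_0U_{(-e^t,e^t)})}{m_c(gB_0U_{[-1,1]})},$$
where $\e_r\to0$ in probability. The boundaries of $\mathsf B$ and $a_t\mathsf B$ are almost surely $\tau$-null, by dilation invariance. We average over $r$ and use \eqref{young} and Corollary \ref{vol} to get $\int\Delta_t\,dm\le0$. Since $\Delta_t\ge0$, it vanishes almost everywhere, for every $t>0$.

On the other hand, by \eqref{rec} and $A$-invariance, for a set of $g$ of positive measure there is $|s|>1$ with $gu_s\in\supp m_c$. For such $g$ we have $\Delta_t(g)>0$ once $e^t>|s|$. This is a contradiction.
\end{proof}

\begin{proposition}[Algebraic fields are invariant]\label{fixed}
Let $Y$ be a countable union of real algebraic varieties on which $H'$ acts algebraically. Then every field on $Y$ is carried by the $H$-fixed points.
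\end{proposition}
\begin{proof}
Recurrent points of an algebraic action of $A$ are fixed. So, by Poincar\'e recurrence for the average, $Q_g$ is carried by the $A$-fixed points for almost all $g$. By \eqref{rec}, it is carried by points fixed also by some $uAu^{-1}\ne A$, and hence by $AU$. By Proposition \ref{two}, for almost every $g$ there is $h\in H'-AUZ$ such that $Q_{gh}$ has this last property too. The groups $AU$ and $hAUh^{-1}$ generate $H$.
\end{proof}

\begin{corollary}\label{flat}
Almost surely, $\tau$ is Lebesgue measure on an $H$-invariant subspace $V\subset W$.
\end{corollary}
\begin{proof}
The flag $S\subset V$ is $H$-invariant by Proposition \ref{fixed}. By Lemma \ref{shear}, $U$ acts trivially on $V/S$. Hence $S=V$.
\end{proof}

\section{The homogeneous carrier}\label{s:car}
Let $k$ be the least dimension of a real analytic submanifold of $\C$ with positive $\nu$-measure, and let $\Sigma$ be a connected one of dimension $k$. A proper analytic subset of $\Sigma$ is a countable union of submanifolds of smaller dimension, so it is $\nu$-null.

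\begin{proposition}\label{carrier}
There exist $L\in\mathcal L_H$ and $g_0\in G$ such that $\Sigma$ is open in $\Y=p(g_0L)$. They satisfy (1) and (3) of Theorem \ref{main}. Distinct $\Ga$-translates of $\Y$ meet in $\nu$-null sets.
\end{proposition}
\begin{proof}
By ergodicity, $\nu(\Ga\Sigma)=1$. By the minimality of $k$, all translates of $\Sigma$ through a typical point $c=p(g)$ have the same germ at $c$. Each jet of this germ, read in the chart $w\mapsto p(g\exp w)$, defines a field of Dirac masses on an algebraic variety. By Proposition \ref{fixed}, all the jets are $H$-invariant. So the vector fields in $\h_c:=\op{Ad}(g)\h$ are tangent to $\Sigma$ for $\nu$-almost all $c\in\Sigma$. By analyticity, this holds for all $c\in\Sigma$.

Let $\mathfrak l$ be the Lie algebra generated by these $\h_c$. It is tangent to $\Sigma$. In the chart at $c$, the tangent space of $\Sigma$ is an $H$-invariant subspace $W'\subset W$. Differentiating $c\mapsto\h_c$ shows that $\op{Ad}(g)^{-1}\mathfrak l\supset[W',\h]=W'$. Hence $\Sigma$ is open in an orbit $\Y$ of the connected group with Lie algebra $\mathfrak l$. Write this group as $g_0Lg_0^{-1}$ with $p(g_0)\in\Sigma$.

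By analyticity, the span of the $\h_c$ is the same whether $c$ ranges over $\Y$, over a non-empty open subset of $\Y$, or over a subset of $\Sigma$ of positive measure. It is an ideal, so it equals $\mathfrak l$. Thus $L\in\mathcal L_H$, and $\Y$ is determined by any of its germs. This proves the last assertion and (1).

Let $\Ga_0$ be the stabilizer of $\Y$ in $\Ga$, and let $J$ be its Zariski closure in $G$. Note that $g_0^{-1}\Ga_0g_0\subset LZ\cap\op N_G(L)$. For $p(g)\in\ga\Y$, the point $g^{-1}\ga J\in G/J$ is well defined almost everywhere, and gives a field. By Proposition \ref{fixed}, $\h_c\subset\op{Lie}(J)$ for $\nu$-almost all $c\in\Y$. Hence $\mathfrak l\subset\op{Lie}(J)$, which is (3).
\end{proof}

\section{Blowups of higher order}\label{s:sheet}
This section is devoted to the proof of the following:

\begin{theorem}\label{full}
Almost surely, $\dim V\ge k$.
\end{theorem}

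Suppose that $\dim V=d<k$ with positive probability. This event is invariant under $\Ga$, under rescaling and under moving the root. Its conditional probability given $c^\circ$ is constant by ergodicity. We condition on it throughout the section. We identify $W/V$ with an $H$-invariant complement $V^\perp$, and write $\Hom$ for the space of $H$-equivariant linear maps $V\to V^\perp$. The invariant subspaces near $V$ are the graphs of small elements of $\Hom$.

\subsection*{Models}
A \emph{model} is the submanifold $M$ which corresponds, in our chart, to $p(g^*\exp(w)\exp(V'))$. Here $w\in\bW$, and $V'$ is the graph of an infinitesimal $\ell\in{}^*\Hom$. We call $M$ \emph{linear} if $w=0$, so that $M=V'$. By the implicit function theorem, $M$ is the graph of $x\mapsto\varphi(w,\ell;x)$ for a standard analytic germ $\varphi$. Define the \emph{height} over $M$ by
$$y_M(x+x^\perp)=x^\perp-\varphi(w,\ell;x)\qquad(x\in{}^*V,\ x^\perp\in{}^*V^\perp).$$

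Moving the root, or changing $V^\perp$, permutes the models and multiplies heights by matrices $1+o(1)$. Replacing $g$ by $gh$ multiplies them by $h^{-1}+o(1)$. Moreover
\begin{equation}\label{null}
\la(M)=0\quad\text{for every model }M,
\end{equation}
since otherwise, by transfer, $\nu$ would charge an analytic submanifold of dimension $d<k$.

The next lemma is a standard consequence of Noetherianity (cf.\ \cite{DD}).

\begin{lemma}\label{poly}
Let $\Psi(b,x)$ be a standard vector-valued analytic germ at $(0,0)$. There is $N$ such that for each infinitesimal $b$, there exist $\sigma\ge0$ and a non-zero real polynomial map $P$ of degree less than $N$ with
$$\Psi(b,x)=\sigma\big(P(\st(x/r))+o(1)\big)\quad\text{for all }x=O(r).$$
\end{lemma}
\begin{proof}
Write $\Psi=\sum_\alpha c_\alpha(b)x^\alpha$. The ideal $I$ generated by the components of all the $c_\alpha$ is generated by those with $|\alpha|<N$, for some $N$. The Taylor remainder of order $N$ lies in $I\cdot(x)^N$ formally, and hence analytically by Krull's theorem. So it is $O(r^N\max_{|\alpha|<N}|c_\alpha(b)|)$. Take $\sigma=\max_{|\alpha|<N}r^{|\alpha|}|c_\alpha(b)|$. If $\sigma>0$, let $P$ have coefficients $\st(r^{|\alpha|}c_\alpha(b)/\sigma)$.
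\end{proof}

We apply this to differences of heights: for any two models,
\begin{equation}\label{diff}
y_M-y_{M'}=\sigma(P\circ\pi+o(1))\quad\text{$\la$-almost everywhere},
\end{equation}
with $P\ne0$ a polynomial on $V$ of degree less than $N$. The remainder estimate holds for $b$ in a standard neighborhood of $0$, so the same $N$ serves for all subspaces near $V$. By compactness we may fix $N$ independent of $V$.

\subsection*{Sheets}
Let $M$ be a model and $0<s=o(r)$. Consider the set $\{w\in\bW:y_M(w)=O(s)\}$. Let $D\subset V$ be the set of $v$ for which its conditional $\la$-probability, given $\pi=v$, is greater than $1/2$.

\begin{definition}
The pair $(M,s)$ is a \emph{sheet} if $D$ has positive measure. We call $s$ its \emph{width} and $D$ its \emph{domain}.
\end{definition}

\begin{lemma}\label{nest}
Let $(M,s)$ and $(M',s')$ be sheets with $s=O(s')$ whose domains meet in positive measure. Then $y_M-y_{M'}=s'(P\circ\pi+o(1))$ for a polynomial $P$ of degree less than $N$, possibly zero. In particular, the first domain is contained in the second.
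\end{lemma}
\begin{proof}
Both heights are $O(s')$ on a set of positive measure. Hence $\sigma=O(s')$ in \eqref{diff}.
\end{proof}

Countably many sheets account for all of them. Take a rational open ball $B\subset W$ meeting $V$, a rational $q\in(\frac12,1)$, and $R\in\mathbb N$. Among all $|w|\le Rr$ and all invariant $d$-dimensional subspaces $V'$, choose a pair which minimizes, up to a factor $2$, the $q$-quantile on $rB$ of the distance to the corresponding submanifold. This quantile is $o(r)$, so the submanifold is a model. Pair these models with all rational quantiles of their heights on rational balls, and keep the pairs which are sheets. We call them \emph{basic}.

Any sheet $(M,s)$ contains more than half of some $rB$, by the density theorem. The model $M'$ chosen for suitable $B,q,R$ then satisfies $y_M-y_{M'}=O(s)$ by \eqref{diff}. So, up to a null set, $\{y_M=O(s)\}$ is an increasing union of the sets attached to basic sheets of width $O(s)$. The choices can be made by Borel functions of $(c,r)$ before passing to the ultraproduct. Therefore the objects defined below from the family of all sheets are measurable.

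\begin{lemma}\label{graph}
Almost surely, for every sheet $(M,s)$ with domain $D$, there is a measurable $f:D\to V^\perp$ such that $\st(y_M/s)=f\circ\pi$ almost everywhere on $\pi^{-1}(D)$.
\end{lemma}
\begin{proof}
Given $v\in V$, draw $w$ and $w'$ independently from $\la$ conditioned on $\pi=v$. (We only use the standard Borel factor generated by $\pi$ and the functions $\st(y_M/s)$ of the sheets involved, with values in the radial compactification of $V^\perp$.) Say that a sheet $(M,s)$ \emph{splits} the pair if
$$v\in D,\qquad y_M(w)=O(s),\qquad y_M(w')-y_M(w)\ne o(s).$$
The last difference then determines a line in $W/V$. By Lemma \ref{nest}, all sheets which split the pair determine the same line. A pair split by a given sheet is almost surely split by a basic one.

Let $\kappa(v)$ be the distribution of this line, a measure of mass at most one. The function $\kappa$ is a covariant observable. By Lemma \ref{root}(3), its conditional mean given $(c^\circ,V)$ does not depend on $v$. If this mean were non-zero, it would give, after normalization, a field on the variety of flags $V\subset V^+\subset W$ with $\dim V^+/V=1$. No such flag is $H$-invariant. So $\kappa=0$ by Proposition \ref{fixed}.

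For $v\in D$, the event $y_M(w)=O(s)$ has positive probability, and on it $\st(y_M(w')/s)=\st(y_M(w)/s)$ almost surely. The claim follows.
\end{proof}

In the next two lemmas we consider the average of the field of a covariant observable, conditioned on $V$. By Lemma \ref{root}(3), this law is invariant under translations by $V$, under dilations, and under $A$. In particular, if $i\ne j$, then
\begin{equation}\label{T}
\text{the law is preserved by a linear map which fixes $V_j$ and contracts $V_i$,}
\end{equation}
namely one of $(e^{-j}a_1)^{\pm1}$. The \emph{density} of a translation invariant random subset of $V$ is the expected proportion of a ball which it occupies.

\begin{lemma}\label{domain}
Almost surely, the domain of every sheet is $V$.
\end{lemma}
\begin{proof}
Let $\mathcal D$ be the closure of the family of domains, for local convergence in measure. It is a covariant observable. By Lemma \ref{nest}, any two of its members are nested or disjoint. For $v,v'\in V$, define the essential union
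$$R(v',v)=\bigcup_{D\in\mathcal D}\{x\in D:\ x+v'\in D,\ x+v\notin D\}.$$
Then $R(v',v)\subset R(0,v)$, and the density of the difference tends to $0$ as $v'\to0$. If $v\in V_j$ and $v'\in V_i$ with $i\ne j$, it follows from \eqref{T} that $R(v',v)=R(0,v)$ almost surely. Likewise $R(v,v')=R(0,v')$. The nesting property shows that $R(v',v)$ and $R(v,v')$ are disjoint. Hence the essential unions
$$R_j=\bigcup_{v\in V_j}R(0,v)$$
are pairwise disjoint.

Each $R_j$ is almost surely null or conull. Indeed, the density of the symmetric difference of $R_j$ and $R_j+tv$ is independent of $t>0$ by dilation invariance, and tends to $0$ with $t$. So $R_j$ is null for all $j$ with at most one exception.

Let $V'\subset V$ be the largest subspace whose translations preserve every member of $\mathcal D$. It contains all the $V_j$ but at most one, and it is $H$-invariant by Proposition \ref{fixed}. So $V/V'$ has at most one weight, and hence $V'=V$.
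\end{proof}

Thus each sheet is conull and has a \emph{profile} $f:V\to V^\perp$, given by Lemma \ref{graph}.

\begin{lemma}\label{profile}
Almost surely, every profile is a polynomial.
\end{lemma}
\begin{proof}
By Lemma \ref{nest}, the profiles which are not polynomials of degree less than $N$ all agree modulo such polynomials and non-zero scalars. Their class, taken to be zero if there are none, is a covariant observable. Let $f$ represent it, and write $\Delta_vf=f(\cdot+v)-f$.

Take $v\in V_j$ and $v'\in V_i$ with $i\ne j$. Let $\eta$ be a linear form on $W/V$ which is an eigenvector of $A$. The real function $\phi=\eta\circ\Delta_v^Nf$ is well defined up to a scalar. For $\e>0$, consider the density of
$$\{x\in V:|\Delta_{v'}\phi(x)|>\e|\phi(x)|\}.$$
It tends to $0$ as $v'\to0$, since translation is continuous in measure, both for $\phi$ and for the indicator function of $\{\phi=0\}$. The map in \eqref{T} fixes $v$ and only rescales $\eta$, so this density is zero. Therefore, almost surely,
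\begin{equation}\label{mixed}
\Delta_{v'}\Delta_v^Nf=0\quad\text{for all }v\in V_j,\ v'\in V_i,\ i\ne j.
\end{equation}

By \eqref{rec}, for almost every $g$ there is $u\ne e$ such that \eqref{mixed} also holds almost surely with $uv,uv'$ in place of $v,v'$. Let $v\in V_j$ be non-zero and $U$-fixed, so that $j>0$. Then $\Delta_v^Nf$ is invariant under $V_i$ and $uV_i$ for all $i\ne j$. These subspaces span $V$, because $\mathsf eV_{j-1}=V_j$. Hence $\Delta_v^{N+1}f=0$.

The set of $v\in V$ such that, for some $n$, $\Delta_{tv}^nf=0$ for all $t\in\R$ is a subspace. It is $H$-invariant by Proposition \ref{fixed} and contains the $U$-fixed vectors, so it is $V$. By Fr\'echet's theorem, $f$ is a polynomial of bounded degree on almost every line parallel to a vector of a fixed basis. Hence it is a polynomial.
\end{proof}

\subsection*{Proof of Theorem \ref{full}}
Let $s=s(c,r)$ be the least $\frac34$-quantile, on $r\mathsf B$, of the distance to an invariant subspace of dimension $d$. We have $s=o(r)$ by Corollary \ref{flat}, and $s>0$ by \eqref{null}. So we get a linear sheet $(V',s)$, where $V'$ is the graph of some $\ell$. Let $y$ be its height and $F$ its profile.

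Since all sheets are conull, no linear sheet has width $o(s)$. Therefore
\begin{equation}\label{nonlin}
F\notin\Hom,
\end{equation}
as otherwise we could replace $\ell$ by $\ell+(s/r)F$. The profile of any other linear sheet either belongs to $\Hom$, or agrees with $F$ modulo $\Hom$ and scalars. Hence the line spanned by $F$, in the space of polynomial maps $V\to W/V$ modulo $\Hom$, is an observable. It is $H$-fixed by Proposition \ref{fixed}. By complete reducibility, $F$ is $H$-equivariant. We have shown that almost surely
\begin{equation}\label{equi}
\text{the profile of every linear sheet is an $H$-equivariant polynomial.}
\end{equation}

We now compute such a profile at a nearby root. For small $x\in{}^*V$, write $\tilde x=x+\ell x\in V'$. Let $y_x$ be the height over the graph of $\ell+\ell_x$, and set
$$\theta(x,x')=y_x\big(\chi(\tilde x,\tilde x+\tilde x')\big).$$
Here $\ell_x\in{}^*\Hom$ is chosen so that the derivative of $\theta(x,\cdot)$ at $0$ has zero image under the equivariant projection $\op{Hom}(V,V^\perp)\to\Hom$. By the implicit function theorem, $\ell_x$ is unique and is a standard analytic function of $(\ell,x)$. It vanishes at $x=0$ and satisfies $\ell_{hx}=\ell_x$, so it has no linear term in $x$. By \eqref{ray}, $\theta(tx',x')=-\ell_{tx'}x'$, which vanishes to second order in $t$.

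By Lemma \ref{poly}, with $v=\st(x/r)$ and $v'=\st(x'/r)$,
$$\theta(x,x')=\sigma\big(P(v,v')+o(1)\big),\qquad\sigma=O(r^2);$$
we take $P=0$ if $\sigma=0$. The properties of $\theta$ are linear conditions on its Taylor coefficients, so they pass to $P$:
\begin{itemize}
\item $P(hv,hv')=hP(v,v')$ for $h\in H$;
\item $P(v,\cdot)\in\Hom$ only if $P(v,\cdot)=0$;
\item the part $P_1$ of $P$ which is linear in $v$ satisfies $P_1(v',v')=0$.
\end{itemize}
Take typical points $w=\tilde x+y(w)$ and $w'=\tilde x+\tilde x'+y(w')$ of $\bW$. Since the linear part of $\chi$ is $w'-w$,
\begin{equation}\label{move}
y_x(\chi(w,w'))=\sigma P(v,v')+s\big(F(v+v')-F(v)\big)+o(\sigma+s).
\end{equation}
The left side is the height of $w'$ over a linear model at the root $c_w$.

We may assume that $\sigma=O(s)$. Indeed, suppose $s=o(\sigma)$. For almost every $w$, \eqref{move} gives a linear sheet at $c_w$ of width $\sigma$ whose profile $P(v,\cdot)$ is not in $\Hom$. So $s(c_w,r)\asymp\sigma$ for almost every $w$. By Lemma \ref{root}(1), we may take such a $c_w$ as the new root. Almost all its neighbors have a value of $s$ comparable to its own, so the case $s=o(\sigma)$ cannot occur there.

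Absorb $\st(\sigma/s)$ into $P$. By \eqref{equi}, \eqref{move} and Lemma \ref{root}(1), the polynomial
$$v'\mapsto F(v+v')-F(v)+P(v,v')$$
is $H$-equivariant for almost every $v$, and hence for every $v$. Its part which is linear in $v$ is
$$K(v,v')=dF_{v'}(v)-dF_0(v)+P_1(v,v').$$
We have $K(v,hv')=hK(v,v')=K(hv,hv')$. As the vectors $hv-v$ span $V$, it follows that $K=0$. Setting $v=v'$ gives $dF_{v'}(v')=dF_0(v')$, so $F$ is affine. Being equivariant, $F$ belongs to $\Hom$. This contradicts \eqref{nonlin}. \qed

\section{Absolute continuity: proof of Theorem \ref{main}}\label{s:ac}
In view of Proposition \ref{carrier}, it remains to prove (2), and we may assume $k\ge1$. Regard $\nu$ as a measure on the disjoint union of the $\Ga$-translates of $\Y$, a $k$-manifold on which $\Ga$ acts smoothly. By the density theorem, $V$ is tangent to this manifold. By Theorem \ref{full}, it is the whole tangent space.

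Choose disjoint charts with conull union, and so view $\nu$ as a measure on an open set $O\subset\R^k$. Each $\ga\in\Ga$ is then a diffeomorphism between conull open subsets of $O$. By \eqref{young}, there are real numbers $r_n\to0$ such that the blowups of $\nu$ at scale $r_n$ converge in probability to Lebesgue measure on $\R^k$. Fix a smooth compactly supported probability density, positive at $0$. For a measure $\sigma$, let $\sigma_n$ be its convolution with this density at scale $r_n$.

Suppose that (2) fails. By ergodicity, $\nu$ is singular. Then $\nu_n\to0$ Lebesgue almost everywhere, so the unit vectors $\psi_n=\sqrt{\nu_n}$ tend weakly to $0$ in $L^2$. By G\'erard's theorem \cite[Theorem 1]{Ge}, after passing to a subsequence, there is a positive measure $\omega$ on the cosphere bundle of $O$ such that
$$\langle\mathsf P\psi_n,\psi_n\rangle\to\int\op{symb}(\mathsf P)\,d\omega$$
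for every classical pseudodifferential operator $\mathsf P$ of order $0$ with compactly supported kernel. The projection of this \emph{defect measure} $\omega$ to $O$ is $\nu$.

We claim that
\begin{equation}\label{defect}
\ga_*\omega=\frac{d\ga_*\nu}{d\nu}\,\omega\qquad(\ga\in\Ga).
\end{equation}
Let $K$ be a compact subset of the range of $\ga$. On $K$, both $\ga_*(\nu_n)$ and $(\ga_*\nu)_n$ are averages of $\ga_*\nu$ against kernels at scale $r_n$ whose integrals tend to $1$. The blowups of $\ga_*\nu$ converge in probability to Lebesgue measure. So the ratio of these two densities tends to $1$ in probability with respect to either of them, and their difference tends to $0$ in $L^1(K)$. Using $(\sqrt a-\sqrt{a'})^2\le|a-a'|$, we get, for any smooth compactly supported $b\ge0$,
$$\limsup_n\big\|\sqrt{\ga_*(\nu_n)}-b\psi_n\big\|^2_{L^2(K)}\le\|\ga_*\nu-b^2\nu\|.$$
The first sequence has defect measure $\ga_*\omega$, since principal symbols are invariant under changes of coordinates. The second has defect measure $b^2\omega$. Letting $b^2\to d\ga_*\nu/d\nu$ in $L^1(\nu)$ proves \eqref{defect}.

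By \eqref{defect}, the conditional measures of $\omega$ over $\nu$ are $\Ga$-equivariant. They define a field on the variety of flags $V^-\subset V\subset W$ with $\dim V/V^-=1$. No such flag is $H$-invariant, which contradicts Proposition \ref{fixed}. \qed

\section{Orbit closures and the lattice criterion}\label{s:app}

\subsection*{Proof of Theorem \ref{orbit}}
We follow Furstenberg's method \cite{Fu} of turning dimension into an invariant measure. There are a compact set $K\subset\Ga\ba G$ and a compact set $E\subset\R$ of positive dimension such that $xu_sa_{-t}\in K$ for all $s\in E$ and $t\ge0$. By Frostman's lemma, $E$ carries a probability measure $\sigma$ with $\sigma(I)\le C|I|^\alpha$ for all intervals $I$, where $\alpha>0$.

Set $a=a_{-\log2}$. Draw $j$ uniformly from $\{0,\dots,n-1\}$ and $s$ from $\sigma$. Then draw $s'$ from $\sigma$ conditioned on the dyadic interval of length $2^{-j}$ containing $s$. Let $\omega$ be a limit point, as $n\to\infty$, of the laws of
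$$(xu_sa^j,\ 2^j(s'-s))\in K\times[-1,1].$$
The variables $s$ and $s'$ have the same law. So the maps $(z,t)\mapsto z$ and $(z,t)\mapsto zu_t$ send $\omega$ to the same $a$-invariant measure $m_0$ on $\overline{xH}$.

We claim that $\omega(\{t\ne0\})>0$. Otherwise, fix $l\in\mathbb N$. With probability tending to one along the subsequence, the conditional measure of $\sigma$ at level $j$ is almost entirely concentrated on three intervals of length $2^{-j-l}$. By the chain rule, the entropy of $\sigma$ at level $n$ is then at most $n(\log3)/l+o(n)$. But this entropy is at least $\alpha n\log2-\log C$, which is a contradiction for large $l$.

Hence every $m_0$-conull set contains a pair $z,zu$ with $u\ne e$. So the leafwise measures of $m_0$ along $U$ are not almost all trivial. The same holds for the average of $m_0$ over $A/\langle a\rangle$, and therefore for one of its ergodic components $m$, supported in $\overline{xH}$. Apply Theorem \ref{main} to $m$. The closed subset of $\C$ corresponding to $\overline{xH'}$ has full $\nu$-measure, so it has positive volume in $p(gL)$. \qed

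\subsection*{Growth of $\Ga$}
Recall that $\psi_\Ga(v)/\|v\|$ is the infimum, over open cones containing $v$, of the exponential growth rate of the Cartan projections of $\Ga$ in the cone.

\begin{proposition}\label{count}
Let $G$ be semisimple, and let $m$ be an $A$-invariant probability measure on $\Ga\ba G$. Suppose that $\nu$ is absolutely continuous on $\C$, and that almost every $m_x^U$ has local dimension $h$ at $e$. Then $\psi_\Ga(v_H)\ge2\rho(v_H)-1+h$.
\end{proposition}
\begin{proof}
Set $\beta=2\rho(v_H)-1=\sum_{j>0}j\dim W_j$, and fix $\eta>0$. Disintegrate $\tm=\int m_c\,d\op{vol}(c)$ over a smooth volume on $\C$. Let $B_1$ be a small neighborhood of $e$ in $U^+AZ$. Choose a compact set $K\subset G$, whose image in $\Ga\ba G$ has measure at least $\frac34$, and a constant $C$ such that for all $g\in K$ and $0<\e<1$,
$$m_{p(g)}(gB_1U_{[-2,2]})\le C,\qquad m^U_{[g]}(U_{[-\e,\e]})\le C\e^{h-\eta}\,m^U_{[g]}(U_{[-1,1]}).$$
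Cover $K$ by finitely many subsets $K_i$ with $K_i^{-1}K_i\subset\mathcal O$, where $\mathcal O$ is a small neighborhood of $e$.

Any two points of $K_i\cap\ga K_ja_t$ differ on the right by an element $b\in\mathcal O\cap a_{-t}\mathcal Oa_t$. The decomposition of $b$ into its contracted, centralized and expanded parts for $A$ is unique. It shows that $a_sba_{-s}$ is small for all $0\le s\le t$. Hence
$$b\in\exp(w)B_1U_{[-e^{-t},e^{-t}]}\quad\text{with both $w$ and $a_tw$ small.}$$
So the projection of $K_i\cap\ga K_ja_t$ to $\C$ has volume $O(e^{-\beta t})$. Disintegrating along $U$, each of its fibers has $m_c$-measure $O(e^{-(h-\eta)t})$. Thus, uniformly in $\ga$ and $t\ge1$,
$$\tm(K\cap\ga Ka_t)=O(e^{-(\beta+h-\eta)t}).$$
By $A$-invariance, the sum of the left side over $\ga\in\Ga$ is at least $\frac12$. Therefore $\Ga\cap Ka_{-t}K^{-1}$ has at least a constant times $e^{(\beta+h-\eta)t}$ elements. As $a_{-t}$ is conjugate to $a_t$, their Cartan projections are within bounded distance of $tv_H$. Let $\eta\to0$.
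\end{proof}

\subsection*{Proof of Theorem \ref{growth}}
The inequality follows from Theorem \ref{main}(2) and Proposition \ref{count}. If $G$ has no rank one factor and $\Ga$ has infinite covolume, then
\begin{equation}\label{gap}
\psi_\Ga\le2\rho-\Theta
\end{equation}
by \cite[Theorem 7.1]{LO2}, which refines a theorem of Quint. This would give $h_U(m)\le1-\Theta(v_H)\le0$, a contradiction. \qed

\subsection*{Proof of Corollary \ref{sln}}
Take $m$, $L$ and $g$ from Theorem \ref{orbit}, and conjugate $\Ga$ so that $g=e$. Here $Z\subset\{\pm1\}$. So $\Ga\cap L$ has finite index in the stabilizer $\Ga_0$ of $\Y=p(L)$, and is Zariski dense in $L$. If $L=H$, we are in case (1).

Otherwise, by Dynkin's classification of the subalgebras containing a principal $\mathfrak{sl}_2$ \cite{Dy}, the group $L$ is split and simple of rank at least two, of type $A$, $B$, $C$ or $G_2$, and $H$ is principal in $L$. The highest root of $L$ takes a value at least $2$ on $v_H$, so $\Theta(v_H)\ge1$ for $L$.

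By Proposition \ref{carrier}, the space $\Ga_0\ba LZ$ maps almost injectively to $\Ga\ba G$. Hence $\tm$, translated by an element of $Z$ if necessary, induces a non-zero finite $A$-invariant measure on $(\Ga\cap L)\ba L$. By Theorem \ref{main}(2), it satisfies the hypotheses of Proposition \ref{count} for the group $L$, with $h=h_U(m)>0$. Now \eqref{gap} shows that $\Ga\cap L$ is a lattice in $L$. \qed

\end{document}
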